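\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\ACC}{\mathsf{ACC}}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\VNP}{\mathsf{VNP}}

\begin{document}

\title{Pseudorandom Power-Sums and a Natural Proofs Barrier\\ for Arithmetic Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
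\maketitle

\begin{abstract}
Algorithms for power-sum decomposition, and for reconstructing other arithmetic circuits, start from an efficient algebraic test that separates structured polynomials from generic ones. Such a test is called an algebraic natural proof. For Boolean circuits, Razborov and Rudich showed that cryptography rules out natural proofs. For general arithmetic circuits, to our knowledge, no such barrier has been derived from a standard cryptographic assumption in any range of parameters.

We prove one. Consider polynomials in $n$ variables of degree less than $\Delta$ in each, with $N=\Delta^n$ coefficients. Assuming subexponentially secure pseudorandom functions in $\NC^1$, we construct such polynomials with circuits of size $(\log N)^{O(n)}$ whose \emph{entire coefficient vector} is pseudorandom. There are then no algebraic natural proofs against univariate circuits of polylogarithmic size, nor against polynomial-size formulas of degree $D$ in up to $\log D/\log\log D$ variables. Assuming a local pseudorandom generator with polynomial stretch, we get size $N^{\eps}$ for \emph{every} number of variables, once $\Delta$ exceeds a constant depending on $\eps$.

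The hard instances can be taken to be power-sums of sparse polynomials. Two layers of constant powers suffice under the local generator assumption, and one layer suffices if there are pseudorandom functions in $\ACC^0$. Given all the coefficients of such a power-sum, no efficient algorithm finds any circuit for it with $N/3$ nodes. Polynomials of constant degree and multilinear polynomials are not covered by our results.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

In the power-sum decomposition problem we are given the coefficients of $P(x)=\sum_{i\le m}f_i(x)^d$ and want to recover the components $f_i$. Linear components give symmetric tensor decomposition, and quadratic ones give the moment problem for mixtures of centered Gaussians. The problem is also one of the simplest cases of arithmetic circuit reconstruction. This paper concerns the limits of efficient algorithms for it, and for reconstruction in general.

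\paragraph{Decomposition from Lower Bounds}
Garg, Kayal and Saha~\cite{GKS20}, building on~\cite{KS19}, gave a scheme that turns a circuit lower bound into a reconstruction algorithm for generic circuits, and applied it to power-sums. Bafna, Hsieh, Kothari and Xu~\cite{BHKX22} greatly improved the parameters. They decompose $\widetilde O(n)$ cubes of generic quadratics, and $n^{\Omega(d)}$ generic $d$-th powers of forms of constant degree. A noise-tolerant version of the scheme appears in~\cite{CGKMS24}. Each of these algorithms begins with a matrix of partial derivatives whose rank is unusually small on structured inputs. A minor of this matrix is an efficiently computable polynomial that vanishes on all structured inputs and not on generic ones.

Bafna, Hsieh, Kothari and Xu ask for evidence of hardness beyond the range of their algorithm. The broader question is where the whole program must stop. Could such polynomials exist for every class of small circuits?

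\paragraph{Algebraic Natural Proofs}
A nonzero polynomial that vanishes on the coefficient vectors of a class is an \emph{equation} for the class. An equation whose size and degree are polynomial in the number of coefficients is an \emph{algebraic natural proof}. The notion is due to Forbes, Shpilka and Volk~\cite{FSV18} and to Grochow, Kumar, Saks and Saraf~\cite{GKSS17}, following Aaronson and Drucker~\cite{AD08}, and it captures most known arithmetic lower bounds. These works ask whether general circuits have such equations. In the Boolean setting the answer is no if pseudorandom functions exist~\cite{RR97}. In the arithmetic setting the corresponding barrier has rested on a conjecture, the existence of succinct hitting sets, which is equivalent to the barrier itself.

\paragraph{The Obstacle}
A Boolean pseudorandom function can be written as a small arithmetic formula, and the values of that formula on Boolean inputs look random. But an equation, or a decomposition algorithm, sees all the coefficients. It therefore sees the values at non-Boolean points too, and there the security of the function says nothing.

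\paragraph{This Work}
We remove this obstacle when the number of variables is small or the individual degrees are moderately large. We add together several arithmetized pseudorandom functions with independent keys, so that what each one leaks is hidden by the later ones and the last one leaks nothing. The result is a small circuit all of whose coefficients look random.

\subsection{Our results}

Let $\cP_{n,\Delta}$ be the space of polynomials in $n$ variables of degree less than $\Delta\ge2$ in each variable, and let $N=\Delta^n$ be its dimension. Asymptotic statements refer to $N\to\infty$, uniformly in $n$ and $\Delta$. Our classes are defined by the shape of an expression, so they make sense over any field.

\begin{definition}[Pseudorandom class]\label{def:pr}
A class $\mathcal C\subseteq\cP_{n,\Delta}$ is \emph{pseudorandom} if there is a prime $p$ with $N^3<p\le N^{O(1)}$, and a distribution on the members of $\mathcal C$ over $\F_p$, such that the following hold for every constant $C$ and all large $N$.
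\begin{enumerate}
\item[(P1)] No Boolean circuit of size $N^C$ distinguishes the coefficient vector of a sample from a uniform vector in $\F_p^N$ with advantage $N^{-C}$.
\item[(P2)] Over $\C$, the class has no equation of degree at most $N^C$ that is computed by a circuit of size $N^C$ with integer constants of at most $N^C$ bits.
\item[(P3)] If the Generalized Riemann Hypothesis (GRH) holds, (P2) remains true for circuits with arbitrary complex constants.
\end{enumerate}
\end{definition}

The assumptions below are stated precisely in Section~\ref{sec:prelims}. The first is the one under which the Razborov--Rudich barrier applies to Boolean formulas. It follows from the subexponential hardness of factoring or of the decisional Diffie--Hellman problem~\cite{NR04}.

\begin{theorem}[Small Circuits Are Pseudorandom]\label{thm:main}
Assume subexponentially secure pseudorandom functions in $\NC^1$. There is a constant $c$ such that the polynomials in $\cP_{n,\Delta}$ with arithmetic circuits of size $(\log N)^{cn}$ form a pseudorandom class.
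\end{theorem}

For one variable, or any constant number, the size is polylogarithmic in $N$. In the usual setting of total degree and polynomial size we obtain the following.

\begin{corollary}[A Natural Proofs Barrier for $\VP$]\label{cor:vp}
Under the same assumption there is a constant $c$ with the following property. Let $D\ge\max(n^2,4)$ and $M=\binom{n+D}{n}$. The polynomials in $\Q[x_1,\dots,x_n]$ of total degree at most $D$ with formulas of size $(D(n\log D)^n)^c$ have no equation of size and degree $M^{O(1)}$, in the sense of (P2) and (P3).

In particular, if $n\le\log D/\log\log D$, then formulas of size $D^{3c}$ have no such equation.
\end{corollary}

Here $M\ge D^{n/2}$. So when $n$ grows, the last statement is the succinct hitting set property of~\cite{FSV18,GKSS17} in this range of $n$ and $D$. For polynomial degree $D=n^{k}$, the size bound is $M^{O(1/k)}$.

Our second theorem needs only polynomial security and allows any number of variables. It also takes us back to power-sums. A polynomial is \emph{$s$-sparse} if it has at most $s$ monomials.

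\begin{theorem}[Bounded Individual Degree and Two-Layer Power-Sums]\label{thm:local}
Assume a pseudorandom generator in $\NC^0$ with polynomial stretch. For every $\eps>0$ there are constants $\Delta_0,w,d$ such that the following classes are pseudorandom:
\begin{enumerate}
\item[(a)] for all $n$ and all $\Delta\ge\Delta_0$, the polynomials in $\cP_{n,\Delta}$ with circuits of size $N^\eps$;
\item[(b)] the univariate polynomials of degree less than $N$ of the form
\[
\sum_{i\le m}\alpha_i\Big(\sum_{j\le N^\eps}\beta_{ij}f_{ij}(x)^w\Big)^d,
\]
where $m=(\log N)^{O(1)}$, the $\alpha_i,\beta_{ij}$ are scalars and each $f_{ij}$ is $N^\eps$-sparse.
\end{enumerate}
\end{theorem}

A single layer suffices under a stronger assumption. It is less established than the other two, and a candidate satisfying it was proposed in~\cite{BIPSW18}.

\begin{theorem}[Power-Sums of Sparse Polynomials]\label{thm:acc}
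Assume subexponentially secure pseudorandom functions in $\ACC^0$. For every $\eps>0$ there are $m,d\le2^{(\log\log N)^{O(1)}}$ such that the univariate polynomials of degree less than $N$ of the form $\sum_{i\le m}\alpha_if_i(x)^d$, with each $f_i$ being $N^\eps$-sparse, form a pseudorandom class.
\end{theorem}

In these two theorems the degree bound applies to the sum. Individual powers may have larger degree.

\begin{corollary}[Hardness of Decomposition]\label{cor:hard}
Take any class from Theorems~\ref{thm:main}, \ref{thm:local} and~\ref{thm:acc}, under its assumption, and draw $P$ from the distribution in (P1). No $N^{O(1)}$-time algorithm that receives all the coefficients of $P$ outputs, with probability $N^{-O(1)}$, an arithmetic circuit for $P$ with at most $N/3$ nodes.
\end{corollary}

Every polynomial in $\cP_{n,\Delta}$ has a circuit of size $O(N)$. So these power-sums cannot be compressed by more than a constant factor, in any form.

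\subsection{Discussion and comparison to prior works}

The closest earlier result is due to Kumar, Ramya, Saptharishi and Tengse~\cite{KRST22}. They show that $\VNP$ has no efficient equations if the permanent is exponentially hard. Their hard instances use exponential sums and are not known to have small circuits. Bl\"aser, Ikenmeyer, Jindal and Lysikov~\cite{BIJL18} give a conditional barrier for varieties arising from matrix completion. In the other direction, Chatterjee et al.~\cite{CKRST20} construct efficient equations for the polynomials in $\VP$ with small integer coefficients. Our instances lie outside that set. Recent work~\cite{Nar26,GGLST26} still treats the barrier for general circuits as conjectural.

Unconditional barriers are known for particular methods: rank methods for tensor and Waring rank~\cite{EGOW18}, and the min-partition rank method for multilinear branching programs~\cite{Kus26}. Our results are conditional, but they apply to general circuits and to all efficient tests. Pseudorandom polynomials that can be evaluated quickly \emph{in the exponent} of a cryptographic group were constructed in~\cite{BGV11}. There the coefficients are never given in the clear.

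The few-variable setting is one of the main proposed routes to $\VP\ne\VNP$ and to derandomization. Strong lower bounds for explicit univariate or constant-variate polynomials would have such consequences~\cite{Koi11,DST21,GKSS22}. The classical bounds in this setting, going back to Strassen~\cite{Str74}, use equations of enormous degree. Theorem~\ref{thm:main} says that no efficient equation can replace them.

For decomposition, finding the smallest number of summands is NP-hard~\cite{Has90}, which says nothing about algorithms that may use more summands. Cryptographic hardness of learning arithmetic circuits~\cite{KS09} concerns a learner who sees examples from the Boolean cube. Corollary~\ref{cor:hard} allows any output circuit and gives the algorithm the whole polynomial. It complements the algorithms of Kaplan, Shpilka and Tal~\cite{KST26}, which reconstruct power-sums of sparse polynomials when the exponent is large enough. In Theorem~\ref{thm:acc} the number of summands exceeds the exponent.

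\paragraph{Open Questions}
We do not settle the specific case raised in~\cite{BHKX22}, namely $\omega(n)$ cubes of dense generic quadratics. Nor do we obtain the barrier for constant degree, for multilinear polynomials, or for polynomial size when the degree is polynomial in $n$. Our circuits always have size exponential in $n$. Size $2^{o(n)}$ with $n<\Delta\le n^{O(1)}$ would, by truncation, give a barrier for degree $n$ in $n$ variables. It would also be interesting to derive Theorem~\ref{thm:acc} from one of the two more standard assumptions.

\subsection{Brief overview of our techniques}

A polynomial in $\cP_{n,\Delta}$ is determined by its values on a grid of $N$ points. We cut the grid into a small number of cells and use one summand for each cell. The summand vanishes on all earlier cells and is pseudorandom on its own cell. Its values on later cells may reveal its key, but the later summands hide them. Cell sizes decrease geometrically, which keeps the degree below $\Delta$ and the number of cells small.

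The cells are cosets of groups of roots of unity. We read Boolean data from their points by Chinese remaindering, an encoding that goes back to Plaisted~\cite{Pla84}. Hiding a polynomial with multiples of a vanishing polynomial is a familiar device in zero-knowledge proofs. The new point is that the mask can be built recursively at an additive cost.

\section{Technical Overview}

We describe the univariate case. The goal is a pseudorandom polynomial of degree less than $\Delta$ with a circuit of size $\mathrm{polylog}\,\Delta$.

\paragraph{Arithmetization with Small Overhead}
Let $h$ be a product of small distinct primes $q_i$, and let $x$ be an $h$-th root of unity. The powers $x^{h/q_i}$ take $q_i$ values each, and together they determine $x$. Call them the digits of $x$. Any function of one digit is a sparse polynomial in $x$ of degree less than $h$. Feed the digits to a pseudorandom function computed by a formula of size $\lambda=\mathrm{polylog}\,\Delta$. This gives a polynomial $G(x)$ with a small circuit and degree less than $\lambda h$ whose values on the $h$-th roots of unity are pseudorandom.

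\paragraph{The Leak}
Write $G=R+(x^h-1)Q$ with $\deg R<h$. The remainder $R$ is pseudorandom, but we know no small circuit for it. The polynomial $G$ has a small circuit, but the quotient $Q$ may reveal the key.

\paragraph{Hiding the Leak}
Choose $h\approx\Delta/\lambda$ and output
\[
P=G+(x^h-1)\,W,\qquad \deg W<\Delta-h .
\]
If $W$ is uniform, it hides $Q$ perfectly and $P$ is pseudorandom. The same holds if $W$ is pseudorandom with an independent key. Producing $W$ is the original problem with the degree reduced by a factor of about $1-1/\lambda$. The recursion makes a single call, so the costs add, and it ends after $\mathrm{polylog}\,\Delta$ steps with a random constant.

\paragraph{More Variables, and Equations}
In $n$ variables we take products of the univariate cells, which raises their number to the power $n$. For equations over $\C$ there is no uniform distribution to hide behind. Instead we fix the keys one cell at a time while keeping the equation nonzero. If this ever fails, we have an efficient equation for the tables of the Boolean function. Reducing it modulo a prime breaks that function.

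\section{Preliminaries and Notation}\label{sec:prelims}

\paragraph{Notations and definitions}
\begin{enumerate}
\item \textbf{Circuits:} Arithmetic circuits have fan-in two, and their leaves are variables or constants. Size is the number of nodes. Logarithms are binary. The \emph{weight} of an integer polynomial is the sum of the absolute values of its coefficients.

\item \textbf{Indistinguishability:} Two distributions are \emph{indistinguishable} if, for every constant $C$ and all large $N$, every Boolean circuit of size $N^C$ has advantage less than $N^{-C}$.

\item \textbf{Primes:} Let $q_1<q_2<\cdots$ be the primes, $h_0=1$ and $h_r=q_1\cdots q_r$. Let $t$ be least with $h_t\ge\Delta$, and put $B=q_t$. Then $t\le\lceil\log\Delta\rceil$ and $B=O(\log^2\Delta)$. Euclid's argument gives $B\le h_{t-1}+1\le\Delta$, so $h_t\le\Delta^2$.

\item \textbf{Addresses:} Let $Z=(\Z_{q_1}\times\dots\times\Z_{q_t})^n$, so that $|Z|\le N^2$. An \emph{address} $z\in Z$ has \emph{digits} $z_{v,i}\in\Z_{q_i}$. We encode it by the indicator bits $e_{v,i,a}=[z_{v,i}=a]$, of which there are $(\log N)^{O(1)}$. The bits with a given $v\in[n]$ form a \emph{block}. For a polynomial $g(e)$ we write $g(z)$ for its value on the encoding of $z$. We put $b=\lceil\log N\rceil^2$.

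\item \textbf{Fields:} The \emph{admissible} fields are $\C$ and the prime fields $\F_p$ with $p>N^3$ and $p\equiv1\pmod{h_t}$. Such a field contains a primitive $h_t$-th root of unity. It also contains $\Delta$ nonzero elements with distinct $h_t$-th powers, because $(p-1)/h_t\ge\Delta$.
\end{enumerate}

\paragraph{Cryptographic assumptions}

\begin{assumption}[Pseudorandom functions in $\NC^1$]\label{ass:nc1}
There are $c,\delta>0$ such that for every large $\kappa$ there is a distribution on Boolean formulas with $\kappa$ inputs and size at most $\kappa^c$ with the following property. No oracle circuit of size $2^{\kappa^\delta}$ distinguishes the function computed by a sample from a uniformly random function with advantage $2^{-\kappa^\delta}$.
\end{assumption}

\begin{assumption}[Pseudorandom functions in $\ACC^0$]\label{ass:acc}
The same holds for circuits of size $\kappa^c$ and some fixed depth, with unbounded fan-in AND, OR and $\mathrm{MOD}_\mu$ gates and NOT gates, for some fixed $\mu$.
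\end{assumption}

\begin{assumption}[Pseudorandom generator in $\NC^0$]\label{ass:nc0}
There is a constant $k$ and, for every large $\kappa$, a map $G:\{0,1\}^\kappa\to\{0,1\}^{\kappa^2}$ in which each output bit depends on at most $k$ input bits. Circuits of size $\kappa^{O(1)}$ distinguish $G$ of a uniform seed from a uniform string only with advantage $\kappa^{-\omega(1)}$.
\end{assumption}

Any polynomial stretch $\kappa^{1+\tau}$ gives Assumption~\ref{ass:nc0} by composing the generator with itself. The standard candidate is Goldreich's~\cite{Gol00}, and the assumption is one of those underlying~\cite{JLS21}.

\paragraph{Standard facts}

\begin{fact}[Schwartz--Zippel]\label{fact:sz}
A nonzero polynomial of degree at most $S$ vanishes at a uniform point of $\Gamma^k$ with probability at most $S/|\Gamma|$, for any finite subset $\Gamma$ of the field.
\end{fact}

\begin{fact}[Linnik; Siegel--Walfisz; see~\cite{IK04}]\label{fact:primes}
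For every $h\ge2$ there is a prime $p\equiv1\pmod h$ with $p\le h^{O(1)}$. If $X$ is large and $h\le\log X$, the interval $(X,2X]$ contains at least $X/(2h\ln X)$ primes that are $1$ modulo $h$.
\end{fact}

\begin{fact}[B\"urgisser~{\cite[Theorem 4.1]{Bur00}}]\label{fact:grh}
Assume GRH. Consider a system of integer polynomial equations in $k$ unknowns, of degree at most $D_0$ with $D_0\ge k$ and of weight at most $W$, that is solvable over $\C$. The number of primes $p\le X$ for which it is solvable over $\F_p$ is at least $\pi(X)/D_0^{O(k)}-X^{1/2}\log(WX)$, where $\pi$ counts primes.
\end{fact}

\begin{fact}[Beigel--Tarui~\cite{BT94}]\label{fact:bt}
For every depth and modulus there is a constant $c$ with the following property. Every $\ACC^0$ circuit of that depth and modulus and of size $s$ computes a function $\psi(Q(e))$. Here $Q$ is a sum of at most $2^{(\log s)^c}$ conjunctions of at most $(\log s)^c$ literals each, and $\psi$ maps integers to $\{0,1\}$.
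\end{fact}

\section{From Pseudorandom Tables to Pseudorandom Polynomials}

All three assumptions enter through the following object.

\begin{definition}[Table generator]\label{def:gen}
A \emph{table generator of degree $\lambda\ge1$ and size $\sigma$} is a finitely supported distribution on polynomials $g(e)$ such that:
\begin{enumerate}
\item each $g$ has degree at most $\lambda$ in every block, and has a circuit of size $\sigma$ with constants in $\Z[1/N!]$;
\item $g(z)\in\{0,\dots,2^b-1\}$ for every $z\in Z$;
\item the \emph{table} $(g(z))_{z\in Z}$ is indistinguishable from a uniform element of $\{0,\dots,2^b-1\}^Z$.
\end{enumerate}
\end{definition}

Since $p>N$, these polynomials make sense over every admissible field.

\begin{theorem}\label{thm:transfer}
Given a table generator of degree $\lambda$ and size $\sigma$, every output of Construction~\ref{con:main} lies in $\cP_{n,\Delta}$ and has a circuit of size
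\[
\big((t+1)\lambda B\big)^n\cdot\sigma\cdot(\log N)^{O(1)}.
\]
Any class that contains all the outputs, over all admissible fields, is pseudorandom.
\end{theorem}

\begin{mdframed}
\begin{construction}[Pseudorandom Polynomial]\label{con:main}\mbox{}
\begin{description}
\item[Input:] A table generator of degree $\lambda$ and an admissible field $\F$.
\item[Output:] A polynomial $P\in\cP_{n,\Delta}$.
\item[Operation:]\mbox{}
\begin{enumerate}
\item \textbf{Choose cell sizes.} Take the numbers $\ell_1,\dots,\ell_T$ from Lemma~\ref{lem:stairs}.
\item \textbf{Choose cells.} Fix a primitive $h_t$-th root of unity $\zeta$ and nonzero $c_1,\dots,c_T\in\F$ with distinct $h_t$-th powers. Put
\[
H_j=\{y\in\F:y^{\ell_j}=c_j^{\ell_j}\},\qquad
\Phi_j(y)=\prod_{l<j}\big(y^{\ell_l}-c_l^{\ell_l}\big).
\]
\item \textbf{Arithmetize.} For each $\bj\in[T]^n$ draw an independent $g_\bj$ from the generator. Obtain $G_\bj(x)$ from $g_\bj(e)$ by substituting $e_{v,i,a}=\chi_{j_v,i,a}(x_v)$, using the polynomials of Lemma~\ref{lem:digits}.
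\item \textbf{Add.} Output
\begin{equation}\label{eq:P}
P(x)=\sum_{\bj\in[T]^n}\Phi_{j_1}(x_1)\cdots\Phi_{j_n}(x_n)\,G_\bj(x).
\end{equation}
\end{enumerate}
\end{description}
\end{construction}
\end{mdframed}

\paragraph{Construction Overview}
The first lemma chooses each cell small enough to fit in the remaining degree, and large enough that few cells are needed.

\begin{lemma}[Cell Sizes]\label{lem:stairs}
There are $T\le(t+1)\lambda B$ numbers $\ell_1\ge\dots\ge\ell_T$ in $\{h_0,\dots,h_t\}$ with sum $\Delta$, such that $R_j=\ell_j+\dots+\ell_T$ satisfies
\[
\lambda(\ell_j-1)<R_j\le\lambda B\ell_j\qquad\text{for all }j.
\]
\end{lemma}

In particular $T\le\Delta$. Each $\ell_j$ divides $h_t$, so $|H_j|=\ell_j$ and $y^{h_t}=c_j^{h_t}$ on $H_j$. The sets $H_j$ are therefore disjoint, and their union $H$ has exactly $\Delta$ elements. The second lemma reads an address from a point without much cost in degree.

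\begin{lemma}[Digits]\label{lem:digits}
For each $j$ there is an injection $y\mapsto(\mathrm{dig}_1(y),\dots,\mathrm{dig}_t(y))$ from $H_j$ to $\Z_{q_1}\times\dots\times\Z_{q_t}$, and there are polynomials $\chi_{j,i,a}(y)$ of degree at most $\ell_j-1$, such that $\chi_{j,i,a}(y)=[\mathrm{dig}_i(y)=a]$ on $H_j$. For fixed $j$ and $i$, all the $\chi_{j,i,a}$ are supported on one set of at most $q_i$ monomials. Their coefficients lie in $\Z[\zeta,1/c_j,1/q_i]$.
\end{lemma}

The sets $H_\bj=H_{j_1}\times\dots\times H_{j_n}$ are the \emph{cells}. There are at most $N$ of them, they partition $H^n$, and we order them lexicographically. Lemma~\ref{lem:digits} gives each $x\in H_\bj$ an address $z(x)\in Z$, and distinct points of one cell have distinct addresses.

\begin{lemma}[Triangularity]\label{lem:tri}
The output $P$ lies in $\cP_{n,\Delta}$. For $x\in H_\bj$,
\begin{equation}\label{eq:tri}
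P(x)=\omega(x)+\eta(x)\,g_\bj(z(x)),
\end{equation}
where $\eta(x)\ne0$ is a fixed scalar and $\omega(x)$ depends only on the $g_{\bj'}$ of earlier cells.
\end{lemma}

The next two lemmas use~\eqref{eq:tri} to transfer security from tables to polynomials.

\begin{lemma}[Indistinguishability]\label{lem:hybrid}
Over an admissible field $\F_p$ with $p\le N^{O(1)}$, the coefficient vector of $P$ is indistinguishable from a uniform vector.
\end{lemma}

\begin{lemma}[From Polynomials to Tables]\label{lem:descend}
Let $\F$ be admissible with $|\F|>S$, and fix $\zeta,c_1,\dots,c_T$. Suppose a nonzero polynomial $E$ of size and degree at most $S$ vanishes on the coefficient vector of every output. Then a nonzero polynomial on $\F^Z$ of size $S+O(N^2)$ and degree at most $S$ vanishes on every table of the generator.
\end{lemma}

\begin{lemma}[Tables Have No Efficient Equation]\label{lem:tables}
Let $S\le N^{O(1)}$. Let $\F=\F_p$ with $2^b<p\le2^{N^{O(1)}}$, or let $\F=\C$ and assume GRH. For large $N$, no nonzero polynomial on $\F^Z$ of size and degree at most $S$ vanishes on every table of the generator.
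\end{lemma}

\paragraph{Putting things together}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Membership in $\cP_{n,\Delta}$ is part of Lemma~\ref{lem:tri}. By repeated squaring, all the polynomials $\Phi_j(x_v)$ and $\chi_{j,i,a}(x_v)$ can be computed with $T(\log N)^{O(1)}$ nodes in total. Each of the $T^n$ summands of~\eqref{eq:P} then costs $\sigma+O(n)$ more. This gives the size bound.

Fact~\ref{fact:primes}, applied to the modulus $h_tN^3$, gives an admissible $\F_p$ with $p\le N^{O(1)}$. So (P1) is Lemma~\ref{lem:hybrid}. Property (P3) follows from Lemmas~\ref{lem:descend} and~\ref{lem:tables} over $\C$.

For (P2), let $S=N^C$ with $C\ge3$. Suppose $E\ne0$ vanishes on all outputs over $\C$, has size and degree at most $S$, and has integer constants of at most $S$ bits. By induction over the circuit, $E$ has weight at most $2^{S2^S}$. So a fixed nonzero coefficient of $E$ has at most $S2^S$ prime divisors. Apply Fact~\ref{fact:primes} with $X=2^{2S}$ and $h=h_t$. It gives a prime $p\in(X,2X]$ with $p\equiv1\pmod{h_t}$ that does not divide this coefficient. Then $\F_p$ is admissible and the reduction $\bar E$ of $E$ is nonzero.

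Choose $\bar\zeta$ and $\bar c_1,\dots,\bar c_T$ for the construction over $\F_p$. Lift each $\bar c_j$ to an integer $c_j$, and let $\zeta\in\C$ be a primitive $h_t$-th root of unity. The $c_j^{h_t}$ are distinct because they are distinct modulo $p$, so these are valid choices over $\C$. The resulting outputs have coefficients in the ring $\Z[\zeta,1/N!,1/c_1,\dots,1/c_T]$. The homomorphism from this ring to $\F_p$ with $\zeta\mapsto\bar\zeta$ sends them to the outputs over $\F_p$. Hence $\bar E$ vanishes on all outputs over $\F_p$. This contradicts Lemmas~\ref{lem:descend} and~\ref{lem:tables}.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:stairs}, \ref{lem:digits} and~\ref{lem:tri}: Cells and digits}

\begin{proof}[Proof of Lemma~\ref{lem:stairs}]
Start with $R_1=\Delta$. While $R_j\ge1$, let $r\le t$ be the largest index with $\lambda(h_r-1)<R_j$. It exists because $h_0=1$. Put $\ell_j=h_r$ and $R_{j+1}=R_j-\ell_j$. We have $\ell_j\le\lambda(\ell_j-1)+1\le R_j$, so the process ends exactly at zero. The $R_j$ decrease, so the $\ell_j$ do not increase.

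If $r<t$, maximality gives $R_j\le\lambda(h_{r+1}-1)\le\lambda B\ell_j$. If $r=t$, then $R_j\le\Delta\le\ell_j$. This proves the upper bound. Applied at the first step that uses $h_r$, it shows that $h_r$ is used at most $\lambda B$ times. Thus $T\le(t+1)\lambda B$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:digits}]
Let $\ell=\ell_j=h_r$, and let $\zeta_i=\zeta^{h_t/q_i}$, a primitive $q_i$-th root of unity. For $i\le r$ and $y\in H_j$, the element $(y/c_j)^{\ell/q_i}$ is a $q_i$-th root of unity. Define $\mathrm{dig}_i(y)$ by $(y/c_j)^{\ell/q_i}=\zeta_i^{\mathrm{dig}_i(y)}$, and put
\[
\chi_{j,i,a}(y)=\frac1{q_i}\sum_{k=0}^{q_i-1}\zeta_i^{-ak}\,(y/c_j)^{k\ell/q_i}.
\]
By orthogonality of characters this equals $[\mathrm{dig}_i(y)=a]$ on $H_j$. Its degree is $\ell-\ell/q_i\le\ell-1$. For $i>r$, put $\mathrm{dig}_i(y)=0$ and let $\chi_{j,i,a}$ be the constant $[a=0]$.

If $r=0$, then $H_j$ is a single point. Otherwise, suppose $y$ and $y'$ have the same digits. Then $(y/y')^{\ell/q_i}=1$ for all $i\le r$. These exponents have greatest common divisor $1$, so $y=y'$.
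\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tri}]
The polynomial $\Phi_j$ has degree $\Delta-R_j$. So the summand $\bj$ of~\eqref{eq:P} has degree at most
\[
\Delta-R_{j_v}+\lambda(\ell_{j_v}-1)<\Delta
\]
in $x_v$. The roots of $\Phi_j$ are exactly the points of $H_1\cup\dots\cup H_{j-1}$. At $x\in H_\bj$, the summand $\bj'$ therefore vanishes unless $j'_v\le j_v$ for all $v$. The summand $\bj$ equals $\eta(x)g_\bj(z(x))$, where $\eta(x)=\prod_v\Phi_{j_v}(x_v)\ne0$. The other surviving summands belong to earlier cells, and $\omega(x)$ is their sum.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:hybrid}: The hybrid argument}

Evaluation on $H^n$ is a linear bijection from $\cP_{n,\Delta}$ to $\F_p^{H^n}$. Its inverse has Boolean circuits of size $N^{O(1)}$. So it suffices to show that the values of $P$ on $H^n$ are indistinguishable from uniform.

Number the cells $1,\dots,L$ in order, and write $g_k$ for the sample belonging to cell $k$. Let $Y_k$ agree with $P$ on the first $k$ cells and be independent and uniform on the others. Then $Y_0$ is uniform and $Y_L$ is the vector of values of $P$. By~\eqref{eq:tri}, $Y_k$ does not depend on $g_{k+1},\dots,g_L$.

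Suppose a circuit of size $N^C$ distinguishes $Y_0$ from $Y_L$ with advantage $N^{-C}$. Then it distinguishes some $Y_{k-1}$ from $Y_k$ with advantage $N^{-C-1}$. By averaging, we can fix $g_1,\dots,g_{k-1}$ and the uniform values on the cells after $k$ while keeping this advantage. The two distributions now differ only on cell $k$. There $Y_{k-1}$ is uniform, and $Y_k(x)=\omega(x)+\eta(x)g_k(z(x))$ with $\omega$ and $\eta$ fixed.

Given a table $\tau\in\{0,\dots,2^b-1\}^Z$, fill cell $k$ with the values $\omega(x)+\eta(x)\tau_{z(x)}$ and run the circuit. If $\tau$ comes from the generator, the circuit sees $Y_k$. If $\tau$ is uniform, these values are independent, because the addresses $z(x)$ are distinct. Each is within statistical distance $p2^{-b}$ of uniform, because $\eta(x)\ne0$. So the circuit sees a distribution within $Np2^{-b}=N^{-\omega(1)}$ of $Y_{k-1}$. We have distinguished the table from uniform with size $N^{O(1)}$ and advantage $N^{-O(1)}$, a contradiction. \qed

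\subsection{Proof of Lemma~\ref{lem:descend}: Fixing one cell at a time}

Compose $E$ with interpolation, and regard it as a nonzero polynomial in the values on $H^n$. This adds $O(N^2)$ nodes and preserves the degree.

By~\eqref{eq:tri}, a choice of $g_1,\dots,g_k$ from the support of the generator determines the values of $P$ on the first $k$ cells. Call the choice \emph{good} if $E$ is still a nonzero polynomial after these values are substituted. The empty choice is good. By hypothesis no choice of length $L$ is good. So there is a good choice $g_1,\dots,g_{k-1}$, with $k\le L$, that has no good extension.

Substitute its values. Since $|\F|>S$, Fact~\ref{fact:sz} lets us fix the variables of the cells after $k$ to constants so that the result is a nonzero polynomial in the variables of cell $k$. Replace the variable of each point $x$ of cell $k$ by $\omega(x)+\eta(x)\tau_{z(x)}$. This is an invertible affine change of variables. It gives a nonzero polynomial $E'(\tau)$ of degree at most $S$ and size $S+O(N^2)$.

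If $\tau$ is the table of some $g_k$, then $g_1,\dots,g_k$ is not good. So $E$ vanishes for all values on the later cells, including the constants we chose. Hence $E'(\tau)=0$. \qed

\subsection{Proof of Lemma~\ref{lem:tables}: Reduction modulo a prime}

We may assume $S\ge N$. Suppose $E'$ is such a polynomial.

First let $\F=\F_p$. A Boolean circuit of size $N^{O(1)}$ can evaluate $E'$ on a table and accept if the value is zero. It accepts every table of the generator. The integers $0,\dots,2^b-1$ are distinct in $\F_p$, so by Fact~\ref{fact:sz} it accepts a uniform table with probability at most $S2^{-b}\le1/2$. This contradicts Definition~\ref{def:gen}.

Now let $\F=\C$. Replace the constants in the circuit of $E'$ by unknowns $\gamma$. The resulting polynomial $E'_\gamma(\tau)\in\Z[\gamma,\tau]$ has degree at most $2^S$ and weight at most $2^{2^S}$. Fix a monomial in $\tau$ whose coefficient in $E'$ is nonzero, and let $\theta(\gamma)$ be its coefficient in $E'_\gamma$. Consider the following system in $\gamma$ and one more unknown $\gamma_0$:
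\begin{itemize}
\item $\gamma_0\,\theta(\gamma)=1$;
\item the coefficient of every monomial in $\tau$ of degree greater than $S$ is zero;
\item $E'_\gamma(\tau)=0$ for every table $\tau$ of the generator.
\end{itemize}
The system is solvable over $\C$. It has at most $S+1$ unknowns, degree at most $2^S+1$ and weight at most $2^{(b+1)2^S}$. Fact~\ref{fact:grh} with $X=2^{S^3}$ shows that it is solvable modulo at least
\[
2^{S^3-O(S^2)}-2^{S^3/2+O(S)}>2^b
\]
primes $p\le X$. One of them exceeds $2^b$. A solution modulo that prime gives a nonzero polynomial over $\F_p$ of size and degree at most $S$ that vanishes on all tables. This is the first case. \qed

\section{Pseudorandom Circuits and Power-Sums}

We now build a table generator from each assumption and examine the shape of the outputs.

\subsection{Proofs of Theorem~\ref{thm:main} and Corollaries~\ref{cor:vp} and~\ref{cor:hard}: General circuits}\label{sec:nc1}

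\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Assumption~\ref{ass:nc1} with $\kappa=(\log N)^{O(1)}$. Take $\kappa$ large enough that $\kappa^\delta\ge\log^2N$, and that $\kappa$ bits can hold the encoding of an address together with an index $i<b$. Draw a formula $F$, and let $F_i(e)$ be its restriction to index $i$, with unused inputs set to zero. Replace negation by $1-y$, conjunction by $yy'$ and disjunction by $1-(1-y)(1-y')$. This turns $F_i$ into an arithmetic formula $\widetilde F_i$ of size and degree $O(\kappa^c)$ that agrees with $F_i$ on Boolean inputs. Put
\[
g=\sum_{i=0}^{b-1}2^i\widetilde F_i .
\]
The table of $g$ consists of the values of $F$ at $b|Z|\le N^{O(1)}$ distinct inputs, so it is indistinguishable from uniform. This is a table generator with $\lambda,\sigma\le(\log N)^{O(1)}$. Since $t,B\le(\log N)^{O(1)}$, Theorem~\ref{thm:transfer} gives size $(\log N)^{O(n)}$.
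\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vp}]
Take $\Delta=D+1$. Since $M\ge(D/n)^n\ge D^{n/2}$, we have $M\le N\le M^4$. In the previous proof $g$ is a formula, and each $\Phi_j$ and $\chi_{j,i,a}$ has a formula of size $O(B\Delta)$. So every output over $\C$ has a formula of size $s=\Delta(\log N)^{O(n)}$.

Replace the constants of such a formula by parameters $\gamma$, and call the result $P_\gamma$. It has degree at most $s$ in $x$. By interpolation, its part of total degree at most $D$ is a fixed rational linear combination of $P_\gamma(kx)$ for $k=0,\dots,s$. For rational $\gamma$, this part has a formula over $\Q$ of size $O(s^2)\le(D(n\log D)^n)^c$.

An equation $E$ as in the corollary vanishes on this part for all rational $\gamma$, and hence for all complex $\gamma$. Regard $E$ as a polynomial on $\cP_{n,\Delta}$ that reads only the coefficients of total degree at most $D$. It is nonzero and vanishes on all outputs, contradicting Theorem~\ref{thm:transfer}. Finally, if $n\le\log D/\log\log D$, then $(n\log D)^n\le(\log D)^{2n}\le D^2$.
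\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
Run the algorithm, and accept if it outputs a circuit with at most $N/3$ nodes that agrees with the input polynomial on $H^n$. This test has size $N^{O(1)}$. Each node of such a circuit can be specified in at most $p+n+2N^2\le p^2$ ways, so there are at most $Np^{2N/3}$ such circuits. A uniform polynomial has uniform values on $H^n$, so it is accepted with probability at most $Np^{-N/3}$. By (P1), a sample from the class is accepted with probability $N^{-\omega(1)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:acc}: Power-sums of sparse polynomials}

We need two lemmas. The first is the usual polarization argument.

\begin{lemma}[Products as Powers]\label{lem:powers}
Over a field of characteristic zero or greater than $d$, every polynomial of total degree at most $d$ in $f_1,\dots,f_k$ is a linear combination of the $(d+1)^k$ powers $(1+s_1f_1+\dots+s_kf_k)^d$ with $s\in\{0,\dots,d\}^k$.
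\end{lemma}

\begin{proof}
As a polynomial in $s$, this power has degree at most $d$ in each $s_i$. So each of its coefficients is a linear combination of its values on the grid. Those coefficients are nonzero multiples of the monomials of degree at most $d$ in $f_1,\dots,f_k$.
\end{proof}

\begin{lemma}[Sparse Factors]\label{lem:sparse}
Let $n=1$, so that $N=\Delta$. For every integer $w\ge1$, each $\Phi_j$ is a product of $w$ polynomials that are $(\lambda BN^{1/w}+1)$-sparse.
\end{lemma}

\begin{proof}
Assign each factor $y^{\ell_l}-c_l^{\ell_l}$ to one class $\nu\in[w]$ with $N^{(\nu-1)/w}\le\ell_l\le N^{\nu/w}$. In a nonempty class, let $l$ be the first index and $l'$ the last. Then $\ell_{l'}$ divides every exponent in the class, because $h_0\mid h_1\mid\dots\mid h_t$. So the product of the class is a polynomial in $y^{\ell_{l'}}$. Its degree in $y$ is at most $R_l\le\lambda B\ell_l\le\lambda BN^{1/w}\ell_{l'}$, by Lemma~\ref{lem:stairs}. An empty class contributes the factor $1$.
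\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acc}]
Call a quantity \emph{tiny} if it is at most $2^{(\log\log N)^{O(1)}}$. Choose $\kappa$ and define $F_i$ as in Section~\ref{sec:nc1}, now using Assumption~\ref{ass:acc}. These circuits have size $(\log N)^{O(1)}$. By Fact~\ref{fact:bt}, $F_i=\psi_i(Q_i)$ on Boolean inputs. Here $Q_i$ is a sum of at most $d_0$ products of $(\log\log N)^{O(1)}$ literals, where $d_0$ is tiny and a negative literal is written $1-e$. Interpolating on $\{0,\dots,d_0\}$, we may take $\psi_i$ to be a polynomial of degree at most $d_0$ with coefficients in $\Z[1/d_0!]$. Then
\[
g=\sum_{i=0}^{b-1}2^i\psi_i(Q_i)
\]
is a table generator of tiny degree $\lambda$. Hence $T$ is tiny too.

Let $n=1$ and fix an integer $w>1/\eps$. After the substitution in Construction~\ref{con:main}, each literal is $(B+1)$-sparse, so each $Q_i$ becomes a polynomial with a tiny number of monomials. The output is a linear combination of $Tb$ terms $\Phi_j\,\psi(Q)$. By Lemma~\ref{lem:sparse}, each term is a polynomial of total degree at most $d=d_0+w$ in $w+1$ polynomials that are $N^{1/w+o(1)}$-sparse. By Lemma~\ref{lem:powers}, it is a linear combination of $(d+1)^{w+1}$ $d$-th powers of $N^\eps$-sparse polynomials. The total number $m=Tb(d+1)^{w+1}$ of powers is tiny. Theorem~\ref{thm:transfer} completes the proof.
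\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}: Local generators}

We use the tree construction of Goldreich, Goldwasser and Micali~\cite{GGM86} with constant depth.

\begin{lemma}\label{lem:local}
Suppose Assumption~\ref{ass:nc0} holds. Fix an integer $u\ge1$ and put $\kappa=\lceil BN^{2/u}\rceil$. There are a constant $A$, a partition of the digits into $u$ groups that each take at most $\kappa$ joint values, and a table generator
\[
g=\sum_{i=0}^{b-1}2^i\,\Psi(\beta_{i1},\dots,\beta_{iA})
\]
with the following structure. The polynomial $\Psi$ is fixed and multilinear. Each $\beta_{ij}$ has the form $\xi^\top M_1(e)\cdots M_u(e)\,\xi'$, where $\xi,\xi'$ are constant vectors and the $M_l$ are $\kappa\times\kappa$ matrices. Each entry of $M_l$ is a sum of monomials containing one indicator for each digit of group $l$, and no other variables. The generator has degree $At$ and size $\kappa^2(\log N)^{O(1)}$.
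\end{lemma}

\begin{proof}
Go through the digits in order, closing a group as soon as it has at least $|Z|^{1/u}$ joint values. This makes at most $u$ groups, each with at most $B|Z|^{1/u}\le\kappa$ values. Pad with empty groups. An address is thus encoded injectively as $(a_1,\dots,a_u)\in[\kappa]^u$.

Draw a uniform seed $s_\emptyset\in\{0,1\}^\kappa$. Let $s_{a_1\dots a_l}$ be the $a_l$-th block of $\kappa$ bits of $G(s_{a_1\dots a_{l-1}})$. The tree has $N^{O(1)}$ nodes and $\kappa\ge N^{2/u}$. Replacing one application of $G$ at a time by a uniform string, from the root down, shows that the leaves are jointly indistinguishable from uniform. The table entry at an address is the integer formed by the first $b\le\kappa$ bits of its leaf.

Bit $i$ of $s_{a_1\dots a_l}$ is a predicate of $k$ bits of its parent. Both the predicate and the $k$ positions are functions of $(a_l,i)$. Unfolding from a leaf to the root gives a $k$-ary tree of positions of depth $u$. The leaf bit is a fixed Boolean function of the seed bits at the $k^u$ final positions and of the $2^k$-bit truth tables of the predicates met on the way. The number $A$ of these bits depends only on $k$ and $u$. Let $\Psi$ be the multilinear polynomial of this function.

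Each of the $A$ bits is found by following one branch of the tree of positions. This is done by a branching program with $\kappa$ states that reads $a_u,\dots,a_1$ once each and remembers the current position, or the answer once it is known. Write the program as a product of matrices
\[
M_l=\sum_a[a_l=a]\,\Pi_{l,a},
\]
where $\Pi_{l,a}$ is the $0/1$ transition matrix on the value $a$, and $[a_l=a]$ is the product of the corresponding indicators. Each digit is read once, so $\beta_{ij}$ has degree at most $t$ in each block, and $g$ has degree at most $At$. Each $\Pi_{l,a}$ has $\kappa$ nonzero entries, so applying $M_l$ to a vector costs $\kappa^2(\log N)^{O(1)}$ operations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
For (a), take $u=\lceil12/\eps\rceil$. Then $\sigma\le N^{\eps/3+o(1)}$ and $(t+1)\lambda B=O(A\log^4\Delta)$. The latter is at most $\Delta^{\eps/3}$ once $\Delta$ exceeds a constant $\Delta_0$. Theorem~\ref{thm:transfer} then gives circuits of size $N^{2\eps/3+o(1)}\le N^\eps$.

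For (b), let $n=1$, fix an integer $w>2/\eps$ and take $u=w^2$. Then $\kappa^w=N^{2/w+o(1)}$, while $\lambda$ and $T$ are $(\log N)^{O(1)}$. Cut $M_1\cdots M_u$ into $w$ segments of $w$ matrices each, absorbing $\xi$ and $\xi'$ into the end segments. Summing over the states at the cuts writes each $\beta_{ij}$ as a sum of at most $\kappa^w$ products of $w$ segment entries.

A segment entry is a linear combination of monomials that contain one indicator for each digit of $w$ groups. By Lemma~\ref{lem:digits}, after the substitution it has at most as many monomials in $x$ as those digits have joint values, which is at most $\kappa^w$. By Lemma~\ref{lem:sparse}, $\Phi_j$ is also a product of $w$ polynomials that are $N^{1/w+o(1)}$-sparse. Apply Lemma~\ref{lem:powers} to each of these products. It shows that $\Phi_j$ and each substituted $\beta_{ij}$ is a linear combination of $N^{2/w+o(1)}$ $w$-th powers of $N^{2/w+o(1)}$-sparse polynomials.

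The output is a linear combination of $Tb$ terms $\Phi_j\Psi(\beta_1,\dots,\beta_A)$. Each term has total degree at most $d=A+1$ in its $A+1$ arguments. By Lemma~\ref{lem:powers}, it is a linear combination of a constant number of powers
\[
(1+s_0\Phi_j+s_1\beta_1+\dots+s_A\beta_A)^d.
\]
Each base is a linear combination of at most $N^\eps$ $w$-th powers of $N^\eps$-sparse polynomials. So every output has the required form with $m=O(Tb)=(\log N)^{O(1)}$, and Theorem~\ref{thm:transfer} applies.
\end{proof}

\end{document}
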